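# The dimension of stationary measures on the circle without separation assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a finitely supported random walk by orientation-preserving real-analytic circle diffeomorphisms with no common invariant probability measure. We prove that every ergodic stationary measure has dimension $\min\{1,h/\chi\}$, where $h$ is the random walk entropy and $-\chi$ is the Lyapunov exponent. No discreteness, separation or arithmetic condition is assumed. In particular, we determine the dimension of the Furstenberg measure of every finitely supported non-elementary random walk on $\mathrm{SL}_2(\mathbb R)$, and we prove the exact overlaps conjecture for non-elementary Möbius iterated function systems.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$. Let $\mu$ be a probability measure with finite support $S\subset \mathrm{Diff}^\omega_+(\mathbb T)$, and let $\nu$ be an ergodic $\mu$-stationary measure. With logarithms to base 2, put
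$$h=\lim_{k\to\infty}\frac1kH(\mu^{*k}),\qquad \chi=-\iint\log f'(x)\,d\mu(f)\,d\nu(x).$$

**Theorem 1.** *If $S$ preserves no probability measure on $\mathbb T$, then*
$$\dim\nu=\min\{1,h/\chi\}.$$

**Corollary 2.** *Let $\mu$ be a finitely supported probability measure on $\mathrm{SL}_2(\mathbb R)$ whose support generates an unbounded, strongly irreducible group. Let $\lambda_1$ be its top Lyapunov exponent and $\nu$ its Furstenberg measure on $\mathbb{RP}^1$.*

1. *$\dim\nu=\min\{1,h/(2\lambda_1)\}$.*
2. *$(\mathbb{RP}^1,\nu)$ is the Poisson boundary of the walk if and only if $h\le2\lambda_1$.*
3. *There is an absolute constant $c>0$ such that $\dim\nu=1$ whenever $\lambda_1\le c\min_{g\in S}\mu(g)$.*

**Corollary 3.** *Let $f_1,\dots,f_k$ be Möbius maps sending a compact interval into itself, with $0<f_i'<1$ there and with no common fixed point in $\mathbb{RP}^1$. If they generate a semigroup freely, then their attractor has Hausdorff dimension $\min\{1,s\}$, where $s$ is the zero of the pressure function.*

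### Previous results

He, Jiao and Xu [HJX], extending Ledrappier [L] and Hochman–Solomyak [HS], proved that $\nu$ is exact dimensional with dimension $h_F/\chi$, where $h_F$ is the Furstenberg entropy. The problem is to compute $h_F$. The formula of Theorem 1 was known in the following situations.

- For **locally discrete** groups of circle diffeomorphisms, even in class $C^{1+\varepsilon}$ [HJX].
- For $\mathrm{SL}_2(\mathbb R)$ under **exponential separation**, for instance for algebraic entries [HS]. This builds on Hochman [H]. Rapaport [R1] treated exponentially separated analytic iterated function systems.
- Without separation, for **self-similar measures** on the line, by OpenAI [O] and Kittle–Kogler [KK]. There are extensions to similarities with virtually solvable rotation group (see [KK]) and to diagonal self-affine systems [R2].

The results in the last item concern virtually solvable groups of affine maps. Their key step adds independent copies of the walk, and Kittle and Kogler stress that it relies on commutativity.

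Theorem 1 removes the discreteness hypothesis of [HJX] for analytic maps and the separation hypothesis of [HS]. Its proof does not use [O, KK]. Instead it exploits nonlinearity and non-amenability. It does not cover self-similar measures, whose maps share the fixed point $\infty$, or general analytic iterated function systems defined only on an interval.

### Method

We observe the random orbit only every $n$ steps, and only to precision $2^{-\chi n}$. The proof has three parts.

- **A.** If $\dim\nu<1$, the law of the present position given these observations has small dimension. This follows from Hochman's inverse theorem by linearization, in the spirit of [H, HS].
- **B.** When the initial point has such a law, the final position nearly determines the last $N$ steps, as a map, to *doubly* exponential precision. The reason is that the derivative of the preceding steps acts as a transversality parameter, much as in Kaufman's proof of the projection theorem. It follows that the observations themselves nearly determine this map.
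- **C.** If $h>\chi\dim\nu$, the observations do not determine this map. We prove this by a Kesten-type spectral gap for the conjugation action, valid at doubly exponential precision.

## 2. Preliminaries

Constants may depend on $\mu$ and $\nu$. Let $S^k$ be the set of products of $k$ elements of $S$, and $B_k$ the set of products of at most $k$ elements of $S\cup S^{-1}$. Fix an integer $b$ with $2|S|+1\le2^b$ and $2^{-b}\le f'\le2^b$ for $f\in S$. We write $d$ for the distance on $\mathbb T$ and $d_\infty$ for the uniform distance between maps.

The *level-$t$* arc $[x]_t$ is the dyadic arc of length $2^{-\lfloor t\rfloor}$ containing $x$. For $t\le0$ it is $\mathbb T$. We write $H(\rho;t)$ for the entropy of a measure $\rho$ with respect to the level-$t$ partition. A *level-$t$ component* of $\rho$ is its normalized restriction to a level-$t$ interval, rescaled to $[0,1)$. Random components are chosen according to $\rho$-mass.

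### 2.1 Quoted results

**(Q1)** [HJX, §§2.2, 3, 4.2] Every ergodic stationary measure has negative Lyapunov exponent. The measure $\nu$ is exact dimensional, $\alpha:=\dim\nu=h_F/\chi$, and $h_F\le h$.

Since $\nu$ is not invariant, $h_F>0$. Thus $0<\alpha\le\min\{1,h/\chi\}$.

**(Q2)** [HJX, §5.2] The semigroup generated by $S$ contains $h_1,h_2$ with the following properties. There are open sets $U_1^\pm,U_2^\pm$ with pairwise disjoint closures such that $h_i^{\pm1}$ maps $\mathbb T\setminus U_i^\mp$ into $U_i^\pm$, with derivative less than 1 there. Each $h_i$ has fixed points, all of them hyperbolic. The attracting ones lie in $U_i^+$ and the repelling ones in $U_i^-$.

**(Q3)** [H, Theorem 2.7] For $\varepsilon>0$ and $m\ge1$ there is $\eta>0$ such that the following holds for all large $M$. Let $\rho_1,\rho_2$ be probability measures on $[0,1]$ with $H(\rho_1*\rho_2;M)<H(\rho_1;M)+\eta M$. Then all but at most $\varepsilon M$ of the levels $k\in\{1,\dots,M\}$ satisfy one of these conditions:

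- with probability $>1-\varepsilon$, a random level-$k$ component $\rho'$ of $\rho_1$ has $H(\rho';m)>(1-\varepsilon)m$;
- with probability $>1-\varepsilon$, a random level-$k$ component $\rho'$ of $\rho_2$ has $H(\rho';m)<\varepsilon m$.

### 2.2 The three propositions

Let $(x_k,f_k)_{k\in\mathbb Z}$ be the stationary process with $x_k\sim\nu$ and $x_{k+1}=f_kx_k$, where $f_k,f_{k+1},\dots$ are independent with law $\mu$ and independent of $(x_j,f_{j-1})_{j\le k}$. Write $f_{[k,l)}$ for the word $(f_k,\dots,f_{l-1})$, and put $F_{k,l}=f_{l-1}\cdots f_k$ and $F_l=F_{0,l}$. Ergodicity and exact dimensionality give, almost surely and in $L^1$,
$$-\tfrac1k\log F_k'(x_0)\to\chi,\qquad -\tfrac1t\log\nu([x_0]_t)\to\alpha. \tag{2.1}$$
Also $\nu(B(x,r))\le r^{3\alpha/4}$ for almost every $x$ and all small $r$. Hence, uniformly as $M\to\infty$,
$$\text{a union of at most $M$ arcs of length at most $M^{-2/\alpha}$ has $\nu$-measure } o(1). \tag{2.2}$$

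For $n\ge1$, define the observations $Z_j=[x_{jn}]_{\chi n}$, and put
$$\mathcal Z_k=\sigma(Z_j:jn\le k),\qquad H_n(T)=H([x_0]_T\mid\mathcal Z_0),\qquad \beta_n=\limsup_{T\to\infty}\frac{H_n(T)}T.$$

Given $A\geq1$, join two elements of $S^N$ if their uniform distance is at most $2^{-2^{AN}}$. Call the connected components *clusters*, and let $U_N$ be the cluster of $F_N$. Put
$$\Delta_n(A)=\limsup_{N\to\infty,\ n\mid N}\frac1NH(U_N\mid x_0,Z_1,\dots,Z_{N/n}).$$

**Proposition A.** *If $\alpha<1$, then $\beta_n\to0$.*

**Proposition B.** *If $\beta_n\to0$, then $\Delta_n(A)\to0$ for every $A$.*

**Proposition C.** *If $h>\alpha\chi$, then $\liminf_n\Delta_n(A)>0$ for some $A$.*

Together these exclude $\alpha<\min\{1,h/\chi\}$, which proves Theorem 1.

### 2.3 Four lemmas

The first lemma is the standard Furstenberg–Kifer compactness argument. The second is the complex form of the classical Schwartz–Sullivan distortion estimate.

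**Lemma 2.1.** *Let $S$ act continuously on a compact metric space $X$. Let $\sigma:S\times X\to\mathbb R$ be continuous, with $\iint\sigma\,d\mu\,dm<0$ for every stationary measure $m$. Put $\sigma_k(x)=\sum_{j<k}\sigma(f_j,F_jx)$. Then $\sup_x\mathbb E\,2^{\tau\sigma_k(x)}\le C2^{-ck}$ for some $\tau\in(0,1]$ and $c,C>0$.*

*Proof.* Some $q$ satisfies $\max_x\mathbb E\sigma_q(x)<0$. Otherwise a limit of Cesàro averages would be a stationary measure with $\iint\sigma\ge0$. For small $\tau$ we then have $\max_x\mathbb E2^{\tau\sigma_q(x)}<1$. The quantity $\max_x\mathbb E2^{\tau\sigma_k(x)}$ is submultiplicative in $k$. ∎

By (Q1) this applies to $\sigma=\log f'(x)$. Thus $w_\infty(x)=\sum_{k\ge0}F_k'(x)$ satisfies
$$\sup_x\mathbb E\,w_\infty(x)^\tau<\infty. \tag{2.3}$$

**Lemma 2.2.** *There is $c_0\in(0,1)$ with the following property. Let $g_1,\dots,g_N\in S\cup S^{-1}$, let $G_k=g_k\cdots g_1$, and let $w\ge\sum_{k=0}^NG_k'(y)$. Then the lifts of all $G_k$ extend holomorphically to the disc $D(y,c_0/w)$, and there*
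$$|G_k'(z)/G_k'(y)-1|\le\min\{1/10,\ Cw|z-y|\}.$$
*Consequently $|(\log G_k')''|\le Cw^2$ on the disc of half the radius.*

*Proof.* The generators extend to a fixed strip on which $g''/g'$ is bounded. Suppose the claim holds for $j<k$. Then $|G_jz-G_jy|\le1.1\,G_j'(y)|z-y|\le1.1c_0$, so $G_jz$ lies in the strip. The chain rule gives $|\ln(G_k'(z)/G_k'(y))|\le Cw|z-y|$, which closes the induction if $c_0$ is small. The last assertion is Cauchy's estimate. ∎

**Lemma 2.3.** *Uniformly in $T\ge0$,*
$$H([x_k]_{T+\chi k}\mid[x_0]_T,f_{[0,k)})+H([x_0]_T\mid[x_k]_{T+\chi k},f_{[0,k)})=o(k).$$

*Proof.* Fix $\varepsilon>0$. Given the word, call $x$ good if $|\log F_k'+\chi k|\le\varepsilon k$ on $B(x,2^{-\varepsilon k})$. By (2.1), (2.3) and Lemma 2.2, $x_0$ is good with probability $1-o(1)$.

Cut a level-$T$ arc into $O(2^{\varepsilon k})$ pieces of length less than $2^{-T-\varepsilon k}$. A piece containing a good point has image of length at most $2^{-T-\chi k}$. Conversely, cut a level-$(T+\chi k)$ arc into $O(2^{3\varepsilon k})$ pieces of length at most $2^{-T-\chi k-3\varepsilon k}$. A piece containing the image of a good point has preimage of length at most $2^{-T}$.

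So when $x_0$ is good, each of the two arcs determines the other up to $O(2^{3\varepsilon k})$ choices. In all cases there are $2^{O(k)}$ choices. ∎

The next lemma propagates smallness around the whole circle. It rests on the identity $\int_{\mathbb T}G'=1$.

**Lemma 2.4.** *There is $C_0$ with the following property. Let $N,s\ge1$ and $F,G\in B_N$. Let $\psi$ be either $\sin\pi(F-G)$, defined using lifts, or $F'-G'$. Suppose $\sup|\psi|\ge2^{-s}$, and put $D=s2^{C_0N}$. Then there is $Y\subset\mathbb T$ with $|Y|\le D$ such that, whenever $0<\rho\le1$ and $d(x,Y)\ge\rho$,*
$$|\psi(x)|\ge2^{-D/\rho},\qquad|\psi'(x)/\psi(x)|\le D/\rho.$$

*Proof.* Choose words of length at most $N$ for $F$ and $G$. Let $w(y)$ be the sum of the derivatives at $y$ of all their partial products. Then $1\le w\le2^{O(N)}$ and $\int_0^1w\le2N+2$.

Start at a maximum point $y_0$ of $|\psi|$, and set $r_i=c_0/(100w(y_i))$ and $y_{i+1}=y_i+r_i$. By Lemma 2.2, $w/w(y_i)\in[0.9,1.1]$ on $[y_i,y_{i+1}]$. Each such interval therefore contributes at least $c_0/200$ to $\int w$, so $O(N)$ of them cover a period.

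On $D(y_i,100r_i)$, the function $\psi$ is holomorphic and bounded by some $M=2^{O(N)}$, with $M\ge1$. Put $s_i=1+\log(M/\sup_{D(y_i,r_i)}|\psi|)$. Since $D(y_i,r_i)\subset D(y_{i+1},3r_{i+1})$, the three circles theorem with radii $r_{i+1},3r_{i+1},9r_{i+1}$ gives $s_{i+1}\le2s_i$. Hence $s_i\le s2^{O(N)}$ along the whole period.

By Jensen's formula, $\psi$ has $O(s_i)$ zeros in $D(y_i,8r_i)$. Dividing by their Blaschke product in that disc leaves a zero-free function $\psi_1$ with $|\psi|\le|\psi_1|\le M$. Harnack's inequality gives $\log(M/|\psi_1|)=O(s_i)$ and $|\psi_1'/\psi_1|=O(s_i/r_i)$ on $D(y_i,2r_i)$.

Let $Y$ consist of the real parts of all these zeros. If $x\in[y_i,y_{i+1}]$ and $d(x,Y)\ge\rho$, each Blaschke factor has modulus at least $\rho$ at $x$ and logarithmic derivative $O(1/\rho+1/r_i)$. Both bounds follow. ∎

## 3. Proof of Proposition A

We write $\mathrm{Av}$ for the average over integers $1\le T\le T_0$. In this section $o(1)$ refers to the limit $T_0\to\infty$ followed by $n\to\infty$.

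### 3.1 A decomposition at a typical scale

Fix $0<\delta<\chi/10$ and let $n$ be large. For $j\ge1$ put $y_j=x_{-jn}$ and $G_j=F_{-jn,0}$, so that $x_0=G_jy_j$. Let $c_j$ be the midpoint of $[y_j]_{\delta n}$, and put $s_j=-\log G_j'(c_j)$. Call $j$ *regular* if
$$\log F_{-jn,\,k-jn}'(c_j)\le-\chi k+\tfrac\delta4\max(k,n)\qquad(0\le k\le jn).$$
For regular $j$, Lemma 2.2 applies with $w=O(2^{\delta n/4})$. So the derivatives of all these maps vary by a factor $1+O(2^{-\delta n/2})$ on $[y_j]_{\delta n}$.

By (2.1), the displayed inequalities hold at $y_j$, with $\delta/8$ in place of $\delta/4$, with probability $1-o(1)$. By Lemma 2.2 again, $j$ is regular with probability $1-o(1)$, uniformly in $j$.

For an integer $T$, put $t_j=T-\lfloor s_j\rfloor$ and
$$E_j(T)=\{j\text{ is regular and }\delta n\le t_j\le(\chi-\delta)n\}.$$
If $i<j$ are regular, then $s_j-s_i\ge(\chi-\delta/4)n-1$. Hence the events $E_j(T)$ are disjoint for fixed $T$. Let $E(T)$ be their union. On $E(T)$, the letter $j$ denotes the unique index that occurs.

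We use two properties of this decomposition. First, $E_j(T)$ and $s_j$ depend only on the word $f_{[-jn,0)}$ and the arc $[y_j]_{\delta n}$, and this word is independent of $y_j$. Second, uniformly over measurable functions $\phi_t:\mathbb T\to[0,1]$,
$$\mathrm{Av}\,\mathbb E\big[1_{E(T)}\phi_{t_j}(y_j)\big]=\frac1{\chi n}\sum_{\delta n\le t\le(\chi-\delta)n}\int\phi_t\,d\nu+o(1). \tag{3.1}$$

To prove (3.1), note that summing over $T$ makes a regular $j$ contribute $\sum_t\phi_t(y_j)$, and the values of $T$ involved lie in $[s_j,s_j+\chi n]$. Along regular $j$ we have $s_j\ge\chi jn/2$, and $s_j/(jn)\to\chi$ almost surely. So, up to an expected error $o(T_0)$, the sum over $T\le T_0$ is the sum of the contributions of the regular $j\le T_0/(\chi n)$. This gives (3.1). In particular,
$$\mathrm{Av}\,\mathbb P(E(T))=1-2\delta/\chi+o(1).$$

### 3.2 Most components are far from uniform

Let $e_m(T)=H(\rho;m)/m$, where $\rho$ is the level-$T$ component of $\nu$ at $x_0$.

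**Lemma 3.1.** *If $\alpha<1$, then for every $\varepsilon>0$ there is $m$ with*
$$\limsup_{T_0\to\infty}\mathrm{Av}\,\mathbb P\big(e_m(T)>(1+\alpha)/2\big)\le\varepsilon^2.$$

*Proof.* Use §3.1 with $m=\lfloor\delta n\rfloor$. Let $\mathcal F$ record whether $E(T)$ occurs and, if it does, the index $j$, the word $f_{[-jn,0)}$ and the arc $[y_j]_{t_j}$. Given these, $y_j$ has law $\nu$ conditioned on that arc.

For a discrete variable $\xi$, write $p(\xi\mid\cdot)$ for the conditional probability of its observed value. On $E(T)$,
$$p([x_0]_{T+m}\mid\mathcal F)\le\frac{\nu(B(y_j,4\cdot2^{-t_j-m}))}{\nu([y_j]_{t_j})}.$$
By exact dimensionality and (3.1), this is at most $2^{-(\alpha-\delta)m}$ outside events of average probability $o(1)$.

On $E(T)$, the arc $[x_0]_T$ has $O(1)$ possible values given $\mathcal F$. So $p([x_0]_T\mid\mathcal F)\ge2^{-\sqrt n}$ there, outside probability $O(2^{-\sqrt n})$. By Markov's inequality for a likelihood ratio, outside probability $2^{-\sqrt n}$ we also have
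$$p([x_0]_{T+m}\mid[x_0]_T)\le2^{\sqrt n}\,p([x_0]_{T+m}\mid[x_0]_T,\mathcal F).$$

Thus $-\log p([x_0]_{T+m}\mid[x_0]_T)\ge(\alpha-\delta)m-2\sqrt n$, outside average probability $O(\delta)+o(1)$. The left side is nonnegative, and its conditional expectation given $[x_0]_T$ is $m\,e_m(T)$. Jensen's inequality gives
$$\mathrm{Av}\,\mathbb E(\alpha-e_m(T))_+\le O(\delta)+o(1).$$
By telescoping, $\mathrm{Av}\,\mathbb Ee_m(T)\to\alpha$. So the same bound holds for $(e_m(T)-\alpha)_+$. Take $\delta$ small and $n$ large, and apply Markov's inequality. ∎

### 3.3 Entropy increase

Fix $0<\varepsilon<(1-\alpha)/2$. Take $m$ from Lemma 3.1 and $\eta\le1$ from (Q3). Choose $M\geq m/(\varepsilon\eta)$ large enough for (Q3). Now apply §3.1 afresh, with $\delta\le\varepsilon\eta\chi/10$ and $n$ large. In this subsection the implied constants in $O(1)$ and $O(\varepsilon)$ are absolute.

Call a measure $\rho_1$ on $[0,1]$ *unsaturated* if a random component $\rho'$, at a uniformly chosen level in $\{1,\dots,M\}$, satisfies $H(\rho';m)>(1+\alpha)m/2$ with probability at most $\varepsilon$. For such $\rho_1$, at most $2\varepsilon M$ levels satisfy the first alternative in (Q3).

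For any $\rho_2$, the entropy $H(\rho_2;M)$ equals, up to $O(m)$, the sum over $k\le M$ of the mean of $H(\rho';m)/m$ over its level-$k$ components. So (Q3) gives an absolute constant $C_1$ such that
$$\rho_1\text{ unsaturated},\ \ H(\rho_2;M)>C_1\varepsilon M\quad\Longrightarrow\quad H(\rho_1*\rho_2;M)\ge H(\rho_1;M)+\eta M. \tag{3.2}$$
In all cases $H(\rho_1*\rho_2;M)\ge H(\rho_1;M)-O(1)$.

Let $\hat s_j$ be $s_j$ rounded down to a multiple of $2^{-M}$. Let $\mathcal B_T$ record whether $E(T)$ occurs and, if it does, the triple $(j,\hat s_j,[y_j]_{t_j})$. Given this triple, $G_j$ and $y_j$ are independent.

On $E(T)$, let $v$ be the left endpoint of $[y_j]_{t_j}$, and put $\ell=2^{-\hat s_j-t_j}\in(2^{-T-1},2^{-T}]$. Write
$$y_j=v+2^{-t_j}\xi_1,\qquad G_j(v)=\ell(P+\xi_2),$$
with $\xi_1,\xi_2\in[0,1)$ and $P\in\mathbb Z$, representing $G_j(v)$ in $[0,1)$. Then
$$x_0=\ell(P+\xi_1+\xi_2)+O(2^{-T-M})\pmod 1. \tag{3.3}$$
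Given $(\mathcal B_T,P)$, the variables $\xi_1,\xi_2$ are independent. Call their laws $\rho_1,\rho_2$. The measure $\rho_1$ is the level-$t_j$ component of $\nu$ at $y_j$.

Conditioning decreases entropy, so (3.2) and (3.3) give
$$\begin{aligned}H([x_0]_{T+M}\mid[x_0]_T)\ge{}&\mathbb E[1_{E(T)}H(\rho_1;M)]-O(1)\\&+\eta M\,\mathbb P\big(E(T),\ \rho_1\text{ unsaturated},\ H(\rho_2;M)>C_1\varepsilon M\big).\end{aligned}$$
The average of the left side tends to $\alpha M$. By (3.1) and telescoping, the average of the first term on the right is $\alpha M(1-2\delta/\chi)+o(1)$. Hence the probability in the last term has average $O(\varepsilon)+o(1)$.

By (3.1), Lemma 3.1 and Markov's inequality, the event that $E(T)$ occurs and $\rho_1$ is not unsaturated has average probability at most $\varepsilon+o(1)$. Therefore
$$\mathrm{Av}\,\mathbb E[1_{E(T)}H(\rho_2;M)]\le O(\varepsilon M)+o(1). \tag{3.4}$$

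Let $\mathcal X$ record which $j\le2T_0/(\chi n)$ are regular, together with their values $\hat s_j$. For consecutive regular indices $i<j$ we have $|\hat s_j-\hat s_i|\le b(j-i)n+2$. Hence $H(\mathcal X)\le C\,T_0(M+\log n)/n$.

For $T\le T_0$, the pair $(\mathcal X,\mathcal Z_0)$ determines $\mathcal B_T$. On $E(T)$ it also determines $\xi_1$ to within $2^{-M}$, because $t_j+M\le\chi n-1$. By (3.3),
$$H([x_0]_{T+M}\mid[x_0]_T,\mathcal X,\mathcal Z_0)\le\mathbb E[1_{E(T)}H(\rho_2;M)]+M\,\mathbb P(E(T)^c)+O(1).$$
Average over $T$, divide by $M$, and use (3.4). The left side telescopes, giving
$$\frac{H_n(T_0)-H(\mathcal X)}{T_0}\le O(\varepsilon)+o(1).$$
Thus $\limsup_n\beta_n=O(\varepsilon)$, and $\varepsilon$ was arbitrary. ∎

## 4. The derivative is not a function of the position

Write $\mathcal Ng=g''/g'$, so that $\mathcal N(gf)=\mathcal Nf+(\mathcal Ng\circ f)f'$. In particular,
$$|\mathcal NF_k(z)|\le Cw_\infty(z)\qquad(k\ge0). \tag{4.1}$$

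**Lemma 4.1.** *There is $\kappa_1>0$ such that, for all $z\in\mathbb T$, $v\in\mathbb R$ and $2^{-L}\le r\le1$,*
$$\mathbb P(|\mathcal NF_L(z)-v|\le r)\le Cr^{\kappa_1}.$$

*Proof.* The formula
$$f\cdot(z,v)=\Big(fz,\ \frac{v-\mathcal Nf(z)}{f'(z)}\Big)$$
defines an action on $\mathbb T\times\mathbb R$. Write $(z_k,v_k)=F_k\cdot(z,v)$.

*Step 1: no nonempty compact set $K$ is mapped into itself by $S$.* Take $h_1,h_2$ from (Q2), and let $R_i$ be the set of repelling fixed points of $h_i$. On each component of $\mathbb T\setminus R_i$, the Koenigs linearizing coordinate $\Phi_i$ is an analytic diffeomorphism onto $\mathbb R$. Hence $\mathcal N\Phi_i$ is analytic off $R_i$ and unbounded on each side of each point of $R_i$.

The chain rule gives $\mathcal Nh_i^k\to\mathcal N\Phi_i$ and $(h_i^k)'\to0$ off $R_i$. If $(z,v)\in K$ and $z\notin R_i$, boundedness of its $h_i$-orbit therefore forces $v=\mathcal N\Phi_i(z)$.

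The projection of $K$ to $\mathbb T$ is infinite, since $S$ has no invariant measure. Applying $h_1$ or $h_2$, we see that infinitely many of its points lie in $U_1^+\cup U_2^+$, whose closure avoids $R_1\cup R_2$. So $\mathcal N\Phi_1=\mathcal N\Phi_2$ on some component of $\mathbb T\setminus(R_1\cup R_2)$. At an endpoint of this component exactly one of the two functions is unbounded. This is a contradiction.

*Step 2: there is no stationary probability measure on $\mathbb T\times\mathbb R$.* Suppose $(z,v)$ has such a law and is independent of the $f_k$. Then $(v_k)$ is tight, so $v-\mathcal NF_k(z)=F_k'(z)v_k\to0$ in probability. By (4.1), $|v|\le Cw_\infty(z)$ almost surely. By (2.3) and independence, $|v|$ is almost surely bounded by a constant. The support of the law then contradicts Step 1.

*Step 3.* The action extends to $\mathbb T\times[-\infty,\infty]$, and by Step 2 every stationary measure is carried by $\{v=\pm\infty\}$. The function $\log\frac{1+|v|}{1+|v_1|}$ extends continuously to that set, with value $\log f_0'(z)$. So Lemma 2.1 applies and gives $\mathbb E(1+|v_k|)^{-\tau}\le C2^{-ck}$.

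Together with (2.3) and (4.1), this gives $c_1,c_2>0$ such that, for $1\le k\le L$ and outside probability $C2^{-c_2k}$,
$$|v_k|\ge2\cdot2^{c_1k},\qquad|\mathcal NF_{k,L}(z_k)|\le2^{c_1k}.$$
In that case
$$|\mathcal NF_L(z)-v|=F_k'(z)\,|\mathcal NF_{k,L}(z_k)-v_k|>2^{-bk}.$$
Take $k=\lfloor b^{-1}\log(1/r)\rfloor$. If this is 0, the lemma is trivial. ∎

**Lemma 4.2.** *There are $\kappa>0$ and an integer $Q\ge10/\chi$ with the following property. For large integers $\Lambda$ and $L=Q\Lambda$, there is an event $\mathcal G$ of probability $1-o(1)$, depending only on $x_0$ and $f_{[0,2L)}$, such that for every $y$ and every real function $\Psi$ on level-$2\Lambda$ arcs,*
$$\mathbb P\big(\mathcal G,\ |\log F_{2L}'(y)-\Psi([x_{2L}]_{2\Lambda})|\le2^{-\Lambda}\ \big|\ x_0=y\big)\le2^{-\kappa\Lambda}.$$

*Proof.* Take $Q\ge10/(\alpha\chi)$ and $\varepsilon=\alpha/16$. Put $z=x_L$ and $g=F_{L,2L}$. Let $\mathcal G=\mathcal G_1\cap\mathcal G_2$, where:

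- $\mathcal G_1$ is the event $(\mu^{*L}*\delta_{x_0})([z]_{\Lambda/2})\le2^{-\alpha\Lambda/4}$;
- $\mathcal G_2$ is the event that $\sum_{k=L}^{2L}F_{L,k}'(z)\le\Lambda$ and that $g$ maps $[z]_{\varepsilon\Lambda}$ into a single level-$2\Lambda$ arc.

Since $x_0$ is independent of $f_{[0,L)}$, Lemma 2.3 with $T=0$ gives
$$I([z]_{\Lambda/2};x_0)\le H([z]_{\Lambda/2}\mid f_{[0,L)})=o(\Lambda).$$
This mutual information is the mean of the logarithm of $(\mu^{*L}*\delta_{x_0})([z]_{\Lambda/2})/\nu([z]_{\Lambda/2})$. The negative part of that logarithm has bounded mean, so the logarithm is $o(\Lambda)$ in probability. By (2.1), $\mathbb P(\mathcal G_1)\to1$.

The first condition in $\mathcal G_2$ has probability $1-o(1)$ by (2.3). By Lemma 2.2 and (2.1), the arc $g([z]_{\varepsilon\Lambda})$ has length at most $2^{-\chi L/2}$ with probability $1-o(1)$. It contains $x_{2L}\sim\nu$. Applying (2.2) to neighbourhoods of the $2^{2\Lambda}$ dyadic endpoints gives $\mathbb P(\mathcal G_2)\to1$.

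Fix $y$ and $\Psi$, and let $p$ be the probability to be bounded. Resample $f_{[L,2L)}$ independently, obtaining $\tilde g$. By Cauchy–Schwarz, $p^2$ is at most the probability that the event holds for both $g$ and $\tilde g$. In that case the function $D=\log g'-\log\tilde g'$ and the arc $J=[z]_{\varepsilon\Lambda}$ satisfy
$$|D(z)-c(g,\tilde g,J)|\le2^{1-\Lambda},\qquad\sup_J|D''|\le C\Lambda^2,$$
where the number $c(g,\tilde g,J)$ depends only on the indicated data.

By Lemma 4.1, conditionally on $z$ and $\tilde g$, the event $|D'(z)|\le2^{-\varepsilon\Lambda/2}$ has probability $O(2^{-\kappa_1\varepsilon\Lambda/2})$.

Otherwise $|D'|\ge2^{-\varepsilon\Lambda/2-1}$ throughout $J$. Given $g$ and $\tilde g$, the point $z$ is then confined, within each such $J$, to an arc of length at most $2^{-\Lambda/2}$. There are at most $2^{\varepsilon\Lambda}$ arcs $J$, and $z$ is independent of $(g,\tilde g)$. In view of $\mathcal G_1$, this case has probability at most $2\cdot2^{\varepsilon\Lambda-\alpha\Lambda/4}$. ∎

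## 5. Proof of Proposition B

Put $\varepsilon_p=\mathbb P(w_\infty(x_0)>c_02^p)$. By (2.3), $\varepsilon_p\to0$ as $p\to\infty$.

**Lemma 5.1.** *Fix $n$. As $K\to\infty$ through multiples of $n$,*
$$I_K:=I(x_K;f_{[0,K)}\mid\mathcal Z_K)\le\beta_n\chi K+o(K).$$
*Moreover, $H_n(T+W)-H_n(T)\le\beta_nW+o(W)$ as $W\to\infty$, uniformly in $T\in\mathbb R$.*

*Proof.* We first show that
$$H(Z_1,\dots,Z_{K/n}\mid f_{[0,K)})=o(K).$$
Reveal $[x_0]_p$, at a cost of $p$ bits, and guess $Z_j$ from the orbit of the midpoint of this arc. Outside probability $\varepsilon_p$, this orbit is asymptotic to that of $x_0$, by Lemma 2.2. Since $\nu$ has no atoms, the probability of a wrong guess has upper limit at most $\varepsilon_p$ as $j\to\infty$. Apply Fano's inequality and let $p\to\infty$.

Combining this with Lemma 2.3, we get, uniformly in $T\ge0$,
$$H([x_K]_{T+\chi K}\mid f_{[0,K)},\mathcal Z_K)=H([x_0]_T\mid f_{[0,K)},\mathcal Z_0)+o(K)=H_n(T)+o(K).$$
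By stationarity,
$$H_n(T+\chi K)-H_n(T)=I([x_K]_{T+\chi K};f_{[0,K)}\mid\mathcal Z_K)+o(K).$$
The mutual information on the right increases to $I_K$ as $T\to\infty$. Averaging over $T=0,\chi K,2\chi K,\dots$ gives $I_K=\beta_n\chi K+o(K)$. Substituting this back gives the second claim for $T\ge0$. The case $T<0$ follows from the case $T=0$ by monotonicity. ∎

Fix $A$, $p$ and $n$, and let $N\to\infty$ through multiples of $n$. The constants below may depend on $A$, but not on $p$ or $n$.

### 5.1 Setup

Apply Lemma 2.4 to $\sin\pi(G-\tilde G)$ for all $G,\tilde G\in S^N$ in different clusters. The exceptional sets contain $2^{O(N)}$ points in total. By (2.2), a $\nu$-random point is at distance at least $2^{-O(N)}$ from all of them, with probability $1-o(1)$. This gives property (i) below, with an integer $T_*=2^{O(N)}$. A second application of the lemma, with $s=T_*$, gives (ii).

Thus, for any sufficiently large integer constant $A_1$, a $\nu$-random point $x$ is *generic* with probability $1-o(1)$, in the sense that the following hold on $B(x,2^{-A_1N})$:

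- (i) if $G,\tilde G\in S^N$ lie in different clusters, then $d(G\,\cdot,\tilde G\,\cdot)>2^{-T_*}$;
- (ii) if $G,\tilde G\in S^N$ and $d_\infty(G,\tilde G)\ge2^{-T_*}$, then $\log|\sin\pi(G-\tilde G)|$ is finite and $2^{A_1N}$-Lipschitz.

Put $\Lambda=2A_1N$. Enlarge $A_1$ so that $\log G'$ is $2^{A_1N}$-Lipschitz for all $G\in S^N$, and so that
$$T_*\,2^{(2b+1)N}\,2^{-\kappa\Lambda}\to0. \tag{5.1}$$
Put
$$L=Q\Lambda,\qquad K=2L+N,\qquad W=2bK+3\Lambda.$$
These are fixed integer multiples of $N$.

Write $y=x_0$, $\gamma=F_{2L}$, $x=\gamma y$ and $F=F_{2L,K}$, so that $x_K=F\gamma y$. Conditioning on $\gamma$ will always mean conditioning on its word. Let $U$ be the cluster of $F$, and let $\theta$ be the conditional law of $y$ given $\mathcal Z_0$. Then $(\theta,y)$, $\gamma$ and $F$ are independent.

**Heavy arcs.** For an integer $T\ge0$, let
$$\Theta_T=\{y':\ \theta([y']_{T+W})\ge2^{-N}\theta([y']_{T-W})>0\}.$$
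Each level-$(T-W)$ arc contains at most $2^N$ of the level-$(T+W)$ arcs making up $\Theta_T$. By Markov's inequality and Lemma 5.1, uniformly in $T$,
$$\mathbb P(y\notin\Theta_T)\le\frac{H_n(T+W)-H_n(T-W)}N\le O(\beta_n)+o(1). \tag{5.2}$$

**A tree on $S^N$.** Let $\hat x$ be the image under $\gamma$ of the midpoint of $[y]_p$. For $0\le T\le T_*$, let $\mathcal P_T$ be the partition of $S^N$ into the connected components of the relation $d(G\hat x,\tilde G\hat x)\le2^{-T}$. These partitions are nested, and $\mathcal P_0$ is trivial.

Say that $G,\tilde G$ *split at* $T<T_*$ if they lie in the same atom of $\mathcal P_T$ and in different atoms of $\mathcal P_{T+1}$. In that case
$$2^{-T-1}<d(G\hat x,\tilde G\hat x)\le2^{bN-T}. \tag{5.3}$$

Let $\Omega_0$ be the event that $x$ is generic, that $d(x,\hat x)\le2^{-2\Lambda}$, and that the event $\mathcal G$ of Lemma 4.2 holds. By Lemma 2.2 and (2.1), $\mathbb P(\Omega_0^c)\le\varepsilon_p+o(1)$. On $\Omega_0$, property (i) shows that $\mathcal P_{T_*}$ refines the partition into clusters.

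### 5.2 Collisions are rare

Say that a *collision* occurs if there are $T<T_*$, a pair $G,\tilde G$ splitting at $T$, and a point $y'\in\Theta_T$ with
$$d(y,y')\le2^{-W},\qquad\tilde G\gamma y'=G\gamma y.$$
We claim that a collision occurs on $\Omega_0$ with probability $o(1)$.

Suppose one occurs on $\Omega_0$. Lemma 2.2, with $w=2^{bK+1}$, gives
$$d(Gx,\tilde Gx)=\tilde G'(x)\,\gamma'(y)\,d(y,y')\,(1+O(2^{-2\Lambda})), \tag{5.4}$$
and this quantity is at most $2^{-2\Lambda}$. By (ii), it is within a constant factor of $d(G\hat x,\tilde G\hat x)$. So (5.3) gives
$$c\,2^{-T-bK}\le d(y,y')\le2^{W-T}.$$

Hence $y'$ lies in $[y]_{T-W}$ or one of its two neighbours. It is therefore within $2^{-T-W}$ of a point $v$ from a list of at most $3\cdot2^N$ points determined by $(\theta,y,T)$. The lower bound on $d(y,y')$ gives $d(y,v)=d(y,y')(1+O(2^{-2\Lambda}))$. Now (5.4) becomes
$$\log\gamma'(y)=\log\frac{|\sin\pi(G-\tilde G)(x)|}{\pi\,\tilde G'(x)\,d(y,v)}+O(2^{-2\Lambda}).$$

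Replacing $x$ by the midpoint of $[x]_{2\Lambda}$ changes the right side by $O(2^{A_1N-2\Lambda})$. Thus
$$|\log\gamma'(y)-\Psi([x]_{2\Lambda})|\le2^{-\Lambda}$$
for a function $\Psi$ determined by $(G,\tilde G,y,v)$. We set $\Psi=0$ where the formula is undefined.

Condition on $(\theta,y)$ and apply Lemma 4.2 to each choice of $(T,G,\tilde G,v)$. The union bound and (5.1) prove the claim.

Let $\Omega$ be the event that $\Omega_0$ holds and there is no collision. Then $\mathbb P(\Omega^c)\le\varepsilon_p+o(1)$.

### 5.3 Decoding

Consider the data $\mathcal O=(\mathcal Z_0,\gamma,[y]_W,x_K)$. For large $N$ they determine the tree and the sets $\Theta_T$. Call $G\in S^N$ *plausible at $T$* if
$$(G\gamma)^{-1}x_K\in[y]_W\cap\Theta_T.$$

Define an $\mathcal O$-measurable probability vector $q$ on $\mathcal P_{T_*}$ by descending the tree. Suppose we are at an atom of $\mathcal P_T$. If it contains elements plausible at $T$, and they all lie in one child, move to that child. Otherwise choose a child with probability proportional to its $\mu^{*N}$-mass.

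On $\Omega$, every element of $\mathcal P_T(F)$ that is plausible at $T$ lies in $\mathcal P_{T+1}(F)$, since otherwise there would be a collision. Also, $F$ itself is plausible at $T$ whenever $y\in\Theta_T$. Hence on $\Omega$,
$$-\log q(\mathcal P_{T_*}(F))\le\sum_{T<T_*}1_{\{y\notin\Theta_T\}}\log\frac{\mu^{*N}(\mathcal P_T(F))}{\mu^{*N}(\mathcal P_{T+1}(F))}.$$

Averaging over $F$ replaces each logarithm by a number $\omega_T(\gamma,[y]_p)\ge0$, and these numbers sum to at most $\log|S^N|\le bN$. Bound $\omega_T(\gamma,[y]_p)$ by the sum of $\omega_T(\gamma,J)$ over all $2^p$ level-$p$ arcs $J$. Since $\gamma$ is independent of $(\theta,y)$, the expectation of the right side is at most
$$2^pbN\sup_T\mathbb P(y\notin\Theta_T).$$

On $\Omega$, the atom $\mathcal P_{T_*}(F)$ determines $U$. Gibbs' inequality, applied conditionally on $\Omega$, and (5.2) give
$$H(U\mid\mathcal O)\le1+bN\,\mathbb P(\Omega^c)+2^pbN\sup_T\mathbb P(y\notin\Theta_T)\le O(\varepsilon_p+2^p\beta_n)N+o(N).$$
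By Lemma 5.1 it follows that
$$H(U\mid\mathcal Z_K,\gamma)\le I_K+H_n(W)+H(U\mid\mathcal O)\le O(\varepsilon_p+2^p\beta_n)N+o(N).$$

Finally, condition the left side further on the whole past up to time $2L$. By the Markov property and stationarity, it becomes $H(U_N\mid x_0,Z_1,\dots,Z_{N/n})$. Thus $\Delta_n(A)=O(\varepsilon_p+2^p\beta_n)$. Let $n\to\infty$ and then $p\to\infty$. ∎

## 6. Proof of Proposition C

### 6.1 Ping-pong elements and parameters

There are $q\ge1$, elements $a_1,\dots,a_{32}\in S^q$ and compact sets $V_i^\pm$ such that:

- the sets $V_i^+$ are pairwise disjoint, and so are the sets $V_i^-$;
- $a_i^{\pm1}$ maps $\mathbb T\setminus V_i^\mp$ into $V_i^\pm$, with derivative at most $1/2$ there.

To construct them, replace $h_1,h_2$ by powers that are represented by words of equal length, and put $U^\pm=U_1^\pm\cup U_2^\pm$. For each of the 32 words $g$ of length five in $h_1,h_2$, take
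$$V^+=g(\mathbb T\setminus U^-),\qquad V^-=g^{-1}(\mathbb T\setminus U^+),\qquad a=gh_1^lg,$$
with $l$ large. Both properties follow from (Q2).

Choose $\rho_0\in(0,1/100)$ so that distinct sets $V_i^+$ are more than $10\rho_0$ apart, and likewise the $V_i^-$. Choose $p_0>0$ with $\mu^{*q}(a_i)\ge p_0/32$ for all $i$. Put $n'=\lfloor\chi n/(2bq)\rfloor$, and fix an integer $R$, independent of $n$, such that for all large $n$
$$(1-p_0/2)^{Rn'/2}\le2^{-bn}. \tag{6.1}$$

Fix a large $n$, and let $N=m(R+1)n$ with $m\to\infty$. Divide $[0,N)$ into $m$ periods, each consisting of a *block* of length $n$ followed by a *gap* of length $Rn$.

For a diffeomorphism $\phi$, put $\delta_\phi(x)=d(\phi x,x)$ and $\|\phi\|=\max\delta_\phi$. Since $S^n$ is finite, we can choose $\sigma=\sigma(n)\in(0,1/4)$ with
$$d_\infty(u,\tilde u)\ge2^{1+bn+bRn+bq}\,\sigma\qquad\text{for all distinct }u,\tilde u\in S^n. \tag{6.2}$$
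We need no lower bound on $\sigma(n)$, because $N\to\infty$ with $n$ fixed.

### 6.2 Choosing a precision

Put $A_0=6b+6C_0+1$ and $A=A_0+1$. These do not depend on $n$. Let $\phi\in B_{3N}$ with $\|\phi\|\ge\sigma$. For large $N$, Lemma 2.4 has two consequences.

**(a)** Every arc of length $\rho_0$ contains a point where $\delta_\phi>2^{-2^{A_0N}}$. Indeed, apply the lemma to $\sin\pi(\phi-\mathrm{id})$. Such an arc contains a point at distance at least $\rho_0/(4D)$ from $Y$.

**(b)** The function $\delta_\phi$ has at most $\log(2/\sigma)\,2^{3C_0N}$ critical values in $(0,\sigma/2)$. Indeed, if it takes a value below $\sigma/2$, then $\sup|\phi'-1|\ge\sigma/2$, and the lemma bounds the number of zeros of $\phi'-1$.

These critical values, over all such $\phi$, together with all distances between elements of $B_{3N}$, form a set of at most $2^{A_0N}$ numbers. By the pigeonhole principle there is $r$ such that
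$$2^{bN}2^{-2^{AN}}\le r,\qquad2^Nr\le2^{-2^{A_0N}},\qquad(r,2^Nr]\text{ contains none of these numbers}. \tag{6.3}$$

Write $\phi\approx\psi$ if $d_\infty(\phi,\psi)\le r$. By (6.3) this is an equivalence relation on $B_{3N}$. Let $X$ be the set of classes meeting $B_{2N}$.

For $g,\tilde g\in B_n$, the map $\phi\mapsto\tilde g\phi g^{-1}$ sends $B_{2N}$ into $B_{3N}$ and changes distances by a factor of at most $2^{bn}<2^N$. So it preserves both $\approx$ and its negation. It therefore induces a partially defined injection of $X$, and an operator of norm at most 1 on $\ell^2(X)$. Images outside $X$ are discarded.

Call a class *active* if it contains some $\phi\in B_{2N}$ with
$$\|\phi\|\ge2^{bq}\sigma\qquad\text{and}\qquad\min\delta_\phi\le\rho_0.$$
Let $\Pi$ be the orthogonal projection of $\ell^2(X)$ onto the span of the active classes. Let $\mathsf M$ be the average of the operators of conjugation by $g$, for $g\sim\mu^{*q}$.

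### 6.3 The spectral gap

**Lemma 6.1.** *For large $N$, $\|\mathsf M\Pi\|\le1-p_0/2$.*

*Proof.* For each active class $c$, fix a representative $\phi_c$ as in the definition. We will declare at most two indices $i$ *exceptional* for $c$, in such a way that the following holds.

> $(*)$ If $i$ is not exceptional for $c$, $i'$ is not exceptional for $c'$, and $a_i\phi_ca_i^{-1}\approx a_{i'}\phi_{c'}a_{i'}^{-1}$, then $i=i'$.

All maps involved have $\|\cdot\|\ge\sigma$. By (6.3), such a map $\phi$ satisfies either $\min\delta_\phi>2^Nr$ or $\min\delta_\phi\le r$. This dichotomy is preserved by $\approx$ and by conjugation by $a_i$. So we can treat the two cases separately. Write $\phi=\phi_c$ and $\psi=a_i\phi a_i^{-1}$.

*Case 1: $\min\delta_\phi>2^Nr$.* Choose a minimum point $z$ of $\delta_\phi$. Declare $i$ exceptional if $d(z,V_i^-)\le2\rho_0$. There is at most one such index. For any other $i$, the map $a_i$ contracts the short arc from $z$ to $\phi z$, so $\min\delta_\psi\le\frac12\min\delta_\phi$.

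Every point $v$ with $\delta_\psi(v)\le\frac32\min\delta_\psi$ then lies within $\rho_0$ of $V_i^+$. Otherwise $a_i^{-1}$ would contract the short arc from $v$ to $\psi v$, giving $\delta_\phi(a_i^{-1}v)<\min\delta_\phi$.

In the situation of $(*)$, the displacement functions of the two conjugates differ by at most $r$, and their minima exceed $2^Nr$. A minimum point of one is therefore within $\rho_0$ of both $V_i^+$ and $V_{i'}^+$. Hence $i=i'$.

*Case 2: $\min\delta_\phi\le r$.* For $t\in(r,2^Nr]$, the components of $\{\delta_\phi<t\}$ are arcs of length at most $\rho_0$, by (a). There are no critical values in this range. So inclusion gives bijections between the components for different $t$, and each component contains a point where $\delta_\phi\le r$. Call the finitely many components for $t=2^{N/2}r$ the *wells* of $\phi$.

The functions $\delta_\psi\circ a_i$ and $\delta_\phi$ agree up to a factor $2^{bq}$, so their sublevel sets are interleaved. This gives a bijection from the wells of $\phi$ to those of $\psi$, under which the $a_i$-image of each well meets the corresponding well. In the same way, the wells of two equivalent maps are in bijection, and corresponding wells meet.

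Declare $i$ exceptional if at least half of the wells of $\phi$ meet $V_i^-$. A well meets at most one $V_i^-$, so at most two indices are exceptional. For any other $i$, more than half of the wells of $\psi$ meet $V_i^+$.

In the situation of $(*)$, there are thus two intersecting wells, one meeting $V_i^+$ and the other meeting $V_{i'}^+$. Hence $i=i'$. This proves $(*)$.

Let $\mathsf A$ be the average of the 32 operators of conjugation by $a_i$. Split $\mathsf A\Pi=\mathsf A_1+\mathsf A_2$ into exceptional and non-exceptional transitions. Both matrices have all row and column sums at most 1. In $\mathsf A_1$, the total weight leaving any class is at most $2/32$. In $\mathsf A_2$, the total weight entering any class is at most $1/32$, by $(*)$. Schur's test gives
$$\|\mathsf A\Pi\|\le\sqrt{2/32}+\sqrt{1/32}<1/2.$$
Finally, $\mathsf M=p_0\mathsf A+(1-p_0)\mathsf M'$ with $\|\mathsf M'\|\le1$. ∎

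### 6.4 Counting

Let $u=(u_1,\dots,u_m)\in(S^n)^m$ be the products over the blocks. Let $\mathbf g$ be the collection of letters in the gaps, and let $\mathbf Z=(Z_1,\dots,Z_{N/n})$. Call $\tilde u\in(S^n)^m$ a *rival* if replacing $u$ by $\tilde u$, while keeping $x_0$ and $\mathbf g$, changes neither $\mathbf Z$ nor $U_N$.

Fix $u$ and $\tilde u$, differing in exactly $e$ coordinates. Let $\tilde F_k$ be the products formed with $\tilde u$. For times $k$ not interior to a block, put $\phi_k=\tilde F_kF_k^{-1}\in B_{2N}$. Then $\phi_0=\mathrm{id}$. Across the $i$-th block, $\phi$ is replaced by $\tilde u_i\phi u_i^{-1}$. In the gaps it is conjugated by the letters.

If $\phi$ and $\phi^+$ are the states before and after the $i$-th block, then $\phi^+u_i=\tilde u_i\phi$. Hence
$$d_\infty(u_i,\tilde u_i)\le\|\phi^+\|+2^{bn}\|\phi\|.$$
If $u_i\ne\tilde u_i$, then (6.2) shows that $\|\phi_k\|\ge2^{bq}\sigma$ throughout one of the gaps adjacent to this block. So this inequality holds throughout at least $e/2$ gaps.

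Now suppose $\tilde u$ is a rival. Clusters have diameter at most $r$, by (6.3), so $\phi_N\approx\mathrm{id}$. Since $\mathbf Z$ is unchanged, $\delta_{\phi_k}(x_k)\le2^{1-\chi n}$ whenever $n\mid k$. In a gap, it follows that during the next $qn'$ steps
$$\min\delta_{\phi_k}\le2^{1-\chi n/2}\le\rho_0.$$

In each of the $R$ length-$n$ pieces of a gap, divide the first $qn'$ steps into $n'$ *slots* of length $q$. We have shown that there is a set $\Gamma$ of at least $e/2$ gaps such that the class of $\phi_k$ is active at the start of every slot in $\Gamma$.

For fixed $\Gamma$, consider the probability over $\mathbf g$ that this happens and that $\phi_N\approx\mathrm{id}$. It is the diagonal matrix coefficient, at the class of the identity, of a product of operators of norm at most 1. Of these, $Rn'|\Gamma|$ equal $\mathsf M\Pi$. By Lemma 6.1 and (6.1), the probability is at most $2^{-bne}$.

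There are at most $2^m$ sets $\Gamma$, and at most $\binom me2^{bne}$ sequences $\tilde u$ differing from $u$ in $e$ places. So the expected number of rivals is at most $4^m$. By Jensen's inequality,
$$H(u\mid x_0,\mathbf g,\mathbf Z,U_N)\le2m.$$

On the other hand, $H(u\mid x_0,\mathbf g)=mH(\mu^{*n})\ge mnh$. An observation at the end of a block has entropy $\alpha\chi n+o(n)$, by (2.1). Each of the other $mR$ observations has entropy $o(n)$ given $\mathbf g$, by Lemma 2.3 with $T=0$. These errors do not depend on $m$. Therefore
$$H(U_N\mid x_0,\mathbf Z)\ge H(u\mid x_0,\mathbf g)-H(\mathbf Z\mid\mathbf g)-2m\ge mn\,\big(h-\alpha\chi-o_{n\to\infty}(1)\big).$$
Dividing by $N=m(R+1)n$ gives
$$\liminf_n\Delta_n(A)\ge\frac{h-\alpha\chi}{R+1}>0.$$
This proves Proposition C and completes the proof of Theorem 1. ∎

## 7. Proofs of the corollaries

**Corollary 2.** By Furstenberg's theory [F], the group preserves no probability measure on $\mathbb{RP}^1$, the stationary measure is unique, $(\mathbb{RP}^1,\nu)$ is a $\mu$-boundary, and $\chi=2\lambda_1$. Passing to $\mathrm{PSL}_2(\mathbb R)$ does not change $h$. So Theorem 1 gives (1).

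With (Q1), it also gives $h_F=\min\{h,2\lambda_1\}$. By the entropy criterion [KV], a $\mu$-boundary is the Poisson boundary exactly when $h_F=h$. This proves (2).

For (3) we use the uniform Tits alternative, as [HS] does for algebraic entries. The generated group $\Gamma$ is not amenable. By [B], there are two words of absolutely bounded length in $S\cup S^{-1}$ that freely generate a free group. Hence some $g\in S$ moves any given unit vector of $\ell^2(\Gamma)$ by at least an absolute constant.

It follows that $\mu_0=(\delta_{\mathrm{id}}+\mu)/2$ has norm at most $1-c'\min_S\mu$ on $\ell^2(\Gamma)$, with $c'>0$ absolute. This bounds the atoms of $\mu_0^{*k}$, so $H(\mu_0^{*k})\ge kc'\min_S\mu$. Also $H(\mu_0^{*k})\le H(\mu^{*k})+\log(k+1)$. Thus $h\ge c'\min_S\mu$, and (1) gives (3). ∎

**Corollary 3.** The upper bound is standard. Each $f_i$ is hyperbolic, so a probability measure invariant under a power of $f_i$ is carried by its two fixed points. Hence, for each $l$, the compositions $f_\omega$ of length $l$ preserve no common probability measure.

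Let $\|f_\omega'\|$ denote the supremum of $f_\omega'$ on the interval. By bounded distortion, $\sum_{|\omega|=l}\|f_\omega'\|^s$ is bounded above and below by positive constants independent of $l$. Give $f_\omega$ weight proportional to $\|f_\omega'\|^s$. By freeness and bounded distortion, the resulting walk satisfies $h=s\chi+O(1)$, and $\chi\to\infty$ as $l\to\infty$. Its stationary measure is carried by the attractor. By Theorem 1, the dimension of this measure tends to $\min\{1,s\}$. ∎
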